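\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
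\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}

\title[Contractible models of rationally connected threefolds]{Topologically contractible affine models of rationally connected threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth projective rationally connected complex threefold with $b_3=0$ is stably birational to a topologically contractible smooth affine variety if and only if its Brauer group vanishes. The hypothesis on $b_3$ cannot be omitted. The proof rests on a construction, valid in every dimension, which makes a variety contractible within its stable birational class when its homology is carried by a chain of rational curves. The criterion applies to irrational conic bundles with discriminant of arbitrarily large degree, and to a nodal quartic double solid that is not stably rational.
\end{abstract}
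\maketitle
\tableofcontents

\section{Introduction}

The affine line is the only topologically contractible smooth complex curve. In dimension $2$ there are many contractible varieties, but Gurjar and Shastri \cite{GS} showed that all of them are rational. In these dimensions, therefore, the topology of a single open subset can determine the function field. The generalized van de Ven question asks for the same conclusion in general.

\begin{question}\cite[Question 8]{AO}\label{vdv}
Must a smooth complex variety be rational if it is topologically contractible?
\end{question}

Liu and Roy \cite{LR} connected this question with the generalized Serre question. They proved that a contractible smooth affine threefold has only trivial algebraic vector bundles if it is rational or, more generally, rationally connected. They also showed that a smooth compactification of a contractible affine variety has no Brauer group. This rules out the threefold of Artin and Mumford \cite{AM}, and they regard it as evidence for a positive answer in dimension $3$.

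The Brauer group is a stable birational invariant. To measure this evidence, one should therefore ask which stable birational classes contain a contractible variety. We say that a variety $Y$ \emph{has a contractible model} if $Y\times\PP^N$ is birational, for some $N$, to a topologically contractible smooth affine variety. Every stably rational variety has one, and a positive answer to Question \ref{vdv} would mean that no other variety does.

\begin{question}\label{which}
Which smooth projective varieties have a contractible model?
\end{question}

Our main theorem answers this for all rationally connected threefolds with trivial intermediate Jacobian. The Brauer group turns out to be the only obstruction.

\begin{theorem}[Theorem \ref{main}]\label{intro main}
Let $Y$ be a smooth projective rationally connected complex threefold with $b_3(Y)=0$. Then $Y$ has a contractible model if and only if $\Br(Y)=0$.

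More generally, let $\Lambda$ be a subring of $\QQ$. Then $Y$ is stably birational to a simply connected $\Lambda$-acyclic smooth affine variety if and only if $\Br(Y)\otimes\Lambda=0$.
\end{theorem}

Thus every rationally connected threefold with $H^3(Y,\ZZ)=0$ has a contractible model. No unirationality or fibration structure is assumed. When $b_3\neq0$ there is a further obstruction, and the statement becomes false (Remark \ref{sharp}).

We deduce the theorem from a criterion that holds in every dimension and does not require rational connectedness.

\begin{theorem}[Theorem \ref{criterion}]
Let $V$ be a smooth quasi-projective complex variety and let $\gamma:C\to V$ be a morphism from a chain of rational curves. If $\gamma$ is a homotopy equivalence and $\gamma^*:\Pic(V)\to\Pic(C)$ is surjective, then $V$ has a contractible model.
\end{theorem}

The idea is as follows. A torus torsor $\cT\to V$ removes the Picard group. We find a homogeneous polynomial $t$ whose complement $\AA^n\setminus\{t=0\}$ has the homotopy type of $\cT\times\Gm$, and we realize the equivalence by an algebraic map on a punctured \'etale neighbourhood of $\{t=0\}$. Along this map we attach the divisor $\{t=0\}$ to $\cT\times\Gm$, after thickening both by affine spaces. The result is contractible because $\AA^n$ is.

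Several ingredients have well-known antecedents. The use of torus torsors in stable birational geometry goes back to Colliot-Th\'el\`ene and Sansuc \cite{CTS}. The attaching step is an affine modification in the sense of Kaliman and Zaidenberg \cite{KZ}, in the spirit of N\'eron's dilatations. Asok, Dubouloz and {\O}stv{\ae}r \cite{ADO} used such modifications to realize $\PP^1$-suspensions by smooth affine varieties. Their models are modifications of affine space and so are rational. Here the stable birational class is prescribed in advance.

Theorem \ref{intro main} applies to irrational conic bundles with discriminant of any degree $d\geq6$ (Example \ref{conic example}). To see that it reaches beyond stably rational varieties, we apply the degeneration method of Voisin and Colliot-Th\'el\`ene--Pirutka \cite{V15,CTP}, with the differential forms of Koll\'ar and Totaro \cite{Kol,Tot}, to a nodal quartic double solid.

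\begin{corollary}[Corollary \ref{irrational model}]
There is a unirational threefold that has a contractible model but is not stably rational.
\end{corollary}

In particular, Question \ref{vdv} has a negative answer in large dimension. Our construction raises the dimension. It does not decide Question \ref{vdv} for contractible threefolds, and we do not settle the generalized Serre question in dimension $3$.

\subsection*{Outline}
Section \ref{obstructions} contains the two obstructions. The attaching step is carried out in Section \ref{modification}, and the criterion for chains is proved in Section \ref{chains}. Section \ref{threefolds} deduces the main theorem, and Section \ref{conics} treats conic bundles.

Varieties are irreducible and quasi-projective, and are defined over $\CC$ unless another field is named. The letter $\Lambda$ denotes a subring of $\QQ$. By the theorems of Hurewicz and Whitehead, a simply connected $\ZZ$-acyclic variety is contractible.

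\section{Obstructions to contractible models}\label{obstructions}

\subsection{The Brauer group}
For contractible affine varieties, the following is proved in \cite[Section 2]{LR}.

\begin{proposition}\label{brauer}
Let $Y$ be a smooth projective variety that is stably birational to a $\Lambda$-acyclic smooth variety $X$. Then $\Br(Y)\otimes\Lambda=0$.
\end{proposition}
\begin{proof}
Let $\ell$ be a prime that is not invertible in $\Lambda$. Then $H^2(X,\mu_\ell)=0$, so $\Br(X)$ has no $\ell$-torsion by the Kummer sequence. If $\bar X$ is a smooth projective compactification of $X$, then $\Br(Y)\cong\Br(\bar X)\subset\Br(X)$. Since $\Br(Y)$ is a torsion group, the assertion follows.
\end{proof}

\subsection{The intermediate Jacobian}
Let $Y$ be smooth, projective and rationally connected, and let $J(Y)$ be the intermediate Jacobian of $H^3(Y)$. A \emph{universal codimension $2$ cycle} is a class in $\CH^2(J(Y)\times Y)$ whose Abel--Jacobi map $J(Y)\to J(Y)$ is the identity \cite{V15}.

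\begin{proposition}
If $Y$ is stably birational to a $\ZZ$-acyclic smooth variety $X$, then $Y$ has a universal codimension $2$ cycle.
\end{proposition}
\begin{proof}
Choose a smooth projective compactification $\bar X$ whose boundary $D=\bigcup D_i$ has simple normal crossings. Acyclicity gives $H^3_D(\bar X,\ZZ)\cong H^3(\bar X,\ZZ)$. The Mayer--Vietoris spectral sequence with supports therefore yields an exact sequence of mixed Hodge structures
\[
0\to\bigoplus_iH^1(D_i,\ZZ)(-1)\to H^3(\bar X,\ZZ)\to\bigoplus_{i<j}H^0(D_i\cap D_j,\ZZ)(-2).
\]
The last group is torsion-free of weight $4$, so the last map vanishes. Hence $\prod_i\Pic^0(D_i)\cong J(\bar X)$, and the Poincar\'e bundles of the $D_i$ provide a universal cycle on $\bar X$.

A product with projective space leaves $J$ unchanged. A blow-up with smooth centre $Z$ replaces $J$ by $J\times\Pic^0(Z)$, and the projections and inclusions are induced by correspondences. By weak factorization, the existence of a universal cycle passes from $\bar X$ to $Y$.
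\end{proof}

\begin{remark}\label{sharp}
Voisin \cite{V15} proved that the desingularization of a very general quartic double solid with seven nodes has no universal codimension $2$ cycle, although its Brauer group vanishes. It therefore has no contractible model. So the hypothesis $b_3=0$ cannot be removed from Theorem \ref{intro main}.
\end{remark}

\section{Attaching a divisor by an affine modification}\label{modification}

For a variety $A$ with a nonzero regular function $t$, we write $A_0$ for the subscheme $\{t=0\}$ and $A^*$ for its complement. The divisor $A_0$ may be singular.

\begin{proposition}\label{attach}
Let $A$ and $Z$ be smooth affine varieties and let $t$ be a nonzero regular function on $A$. Let $i:A^*\to Z$ be a closed immersion with trivial normal bundle, and assume that $t|_{A^*}$ extends to a unit on $Z$. Then $Z$ is an open subset of a smooth affine variety $X$ such that $i$ extends to a closed immersion $A\to X$ inducing an isomorphism
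\[
H_*(A,A^*;\ZZ)\xrightarrow{\ \sim\ }H_*(X,Z;\ZZ).
\]
\end{proposition}
\begin{proof}
Denote the unit on $Z$ again by $t$. Put $d=\dim A$ and $c=\dim Z-d$. Let $J\subset\cO(Z)$ be the ideal of $A^*$, and choose $n_1,\dots,n_c\in J$ that form a basis of $J/J^2$.

Lift a finite set of generators of the algebra $\cO(A)$ to elements $a_1,\dots,a_m\in\cO(Z)$. Then $\cO(Z)=\CC[t^{\pm1},a_1,\dots,a_m]+J$. Hence there is a subalgebra $B\subset\cO(Z)$ with $B[t^{-1}]=\cO(Z)$ that is generated by $t$, the $a_j$, and finitely many elements of $J$ including the $n_j$. For $I=B\cap J$ we have $B/I=\cO(A)$.

The finitely generated $B$-module $I/((n_1,\dots,n_c)+I^2)$ vanishes after inverting $t$, so some power $t^e$ annihilates it. Choose generators $q_k$ of $I$ and write
\[
t^eq_k=\sum_jb_{kj}n_j+p_k,\qquad b_{kj}\in B,\quad p_k\in I^2.
\]
Inside $\cO(Z)$, define
\[
z_j=t^{-2e-2}n_j,\qquad w_k=t^{-2e-2}p_k,\qquad B'=B[z_j,w_k],\qquad I'=(z_j,w_k)B'.
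\]
Then $q_k\in t^{e+2}I'$, and so $p_k\in t^{2e+4}I'^2$. In particular,
\begin{equation}\label{key}
I\subset t^2I'\qquad\text{and}\qquad w_k\in t^2I'^2.
\end{equation}
Let $X=\Spec B'$. It is a variety of dimension $d+c$ with $X^*=Z$. From $B'=B+I'$ and $I\subset I'\subset J$ we get $B'/I'=\cO(A)$. This is the required extension of $i$.

\smallskip
\textbf{Claim 1.} $X$ is smooth.

It suffices to consider a maximal ideal $\mathfrak m\subset B'$ containing $t$. By \eqref{key}, both $I$ and the $w_k$ lie in $\mathfrak m^2$. Thus $B'/\mathfrak m^2$ is a quotient of a polynomial ring in $c$ variables over $B/I=\cO(A)$. As $A$ is smooth, $\dim\mathfrak m/\mathfrak m^2\leq d+c$.

\smallskip
\textbf{Claim 2.} $X_0\cong A_0\times\AA^c$, with second projection $z=(z_1,\dots,z_c)$ and with $A_0$ as the zero section.

By \eqref{key}, the map $B\to B'/tB'$ factors through $\cO(A_0)$, and the map
\[
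\cO(A_0)[\zeta_1,\dots,\zeta_c]\longrightarrow B'/tB',\qquad\zeta_j\longmapsto z_j,
\]
is surjective. Also by \eqref{key}, the $z_j$ generate $I'/I'^2$. This module is locally free of rank $c$ by Claim 1, so they form a basis. Consequently $\bigoplus_kI'^k/I'^{k+1}$ is the polynomial ring over $\cO(A)$ in the $z_j$. It has no $t$-torsion, so the associated graded ring of $B'/tB'$ is the polynomial ring over $\cO(A_0)$ in the $z_j$. A nonzero polynomial therefore has nonzero image, as one sees from its part of lowest degree. This proves the claim.

\smallskip
Poincar\'e--Lefschetz duality gives
\[
H_k(A,A^*;\ZZ)\cong H_c^{2d-k}(A_0,\ZZ),\qquad H_k(X,Z;\ZZ)\cong H_c^{2d+2c-k}(X_0,\ZZ).
\]
Under these isomorphisms, the map induced by $A\to X$ is multiplication by the Thom class of $A$ in $X$, restricted to $X_0$. Near $A$, the map $z:X\to\AA^c$ is a submersion with zero fibre $A$. Hence this Thom class is the pullback under $z$ of the class of the origin. By Claim 2, multiplication by it is the K\"unneth isomorphism $H^*_c(A_0,\ZZ)\to H_c^{*+2c}(A_0\times\AA^c,\ZZ)$.
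\end{proof}

\section{Contractible varieties from chains of rational curves}\label{chains}

A \emph{chain of rational curves} is a nodal curve $C=C_1\cup\dots\cup C_r$, with $r\geq1$ and $C_i\cong\PP^1$, in which consecutive components meet in one point and there are no other intersections. It is determined up to isomorphism by $r$, and the degrees on the components identify $\Pic(C)$ with $\ZZ^r$.

We use the following standard facts on toric surfaces \cite[Chapters 5 and 10]{CLS}. Fix $m\geq3$ and define vectors in $\ZZ^2$ by
\[
e_0=(1,0),\qquad e_1=(0,1),\qquad e_{i+1}=me_i-e_{i-1}\quad(1\leq i\leq r).
\]
The cones $\langle e_i,e_{i+1}\rangle$ define a smooth toric surface $P$. It is the minimal resolution $\pi:P\to\Pi$ of the cyclic quotient singularity $(\Pi,o)$ given by the cone $\langle e_0,e_{r+1}\rangle$. The reduced exceptional curve is the chain $C$, with $C_i^2=-m$, and $\Pic(P)\to\Pic(C)$ is an isomorphism.

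In coordinates $u_0,\dots,u_{r+1}$, put
\[
\mu_i=\prod_{j\neq i,i+1}u_j\quad(0\leq i\leq r),\qquad R=\AA^{r+2}\setminus\{\mu_0=\dots=\mu_r=0\}.
\]
Cox's quotient map $R\to P$ is the $\Gm^r$-torsor associated with a basis $M_1,\dots,M_r$ of $\Pic(P)$.

\begin{theorem}\label{criterion}
Let $V$ be a simply connected smooth variety and let $\gamma:C\to V$ be a morphism from a chain of rational curves. Assume that
\begin{enumerate}
\item $\gamma_*:H_*(C,\Lambda)\to H_*(V,\Lambda)$ is an isomorphism, and
\item $\gamma^*:\Pic(V)\to\Pic(C)$ is surjective.
\end{enumerate}
Then, for some $N$, the variety $V\times\AA^N$ is birational to a simply connected $\Lambda$-acyclic smooth affine variety.
\end{theorem}
\begin{proof}
Choose line bundles $L_i$ on $V$ with $\gamma^*L_i\cong M_i|_C$, and let $\cT\to V$ be the associated $\Gm^r$-torsor. The boundary map $\pi_2(V)\to\pi_1(\Gm^r)$ sends the classes of the $C_j$ to a basis. Hence $\cT$ is simply connected.

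Lemma \ref{extension} below provides, for large $m$, an affine \'etale morphism $\Pi'\to\Pi$ with a single point over $o$, and a morphism
\[
\Gamma:P'=P\times_\Pi\Pi'\longrightarrow V
\]
that extends $\gamma$ and satisfies $\Gamma^*L_i\cong M_i|_{P'}$. Thus $R\times_\Pi\Pi'\cong\Gamma^*\cT$. In particular, we have a morphism
\begin{equation}\label{torsor map}
R\times_\Pi\Pi'\longrightarrow\cT.
\end{equation}

\textbf{Step 1: the polynomial.} Let $A=\AA^{r+2}\times\AA^{r+1}$, with coordinates $(u,v)$, and define
\[
t=\sum_{i=0}^rv_i\mu_i(u),\qquad\psi(u,v)=(u_0,\,tu_1,\,u_2,\dots,u_{r+1}).
\]
The map $(u,t):A^*\to R\times\Gm$ is a Zariski locally trivial bundle of affine spaces. The map
\[
(\psi,t):A^*\longrightarrow R\times\Gm
\]
differs from it by an automorphism of $R\times\Gm$, so it is such a bundle as well.

Embed $\Pi$ in an affine space by nonconstant characters that generate $\cO(\Pi)$. On $R$ these characters become monomials in $u$. Each monomial is divisible by $u_1$, because $e_1$ is interior to the cone of $\Pi$. Therefore the composite $A^*\xrightarrow{\psi}R\to P\to\Pi$ extends to a morphism $s:A\to\Pi$ whose coordinates are homogeneous polynomials divisible by $t$. In particular, $s(A_0)=\{o\}$.

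\smallskip
\textbf{Step 2: a contractible neighbourhood.} Let $\Pi_\epsilon$ be the intersection of $\Pi$ with an open polydisc centred at $o$, small enough that $\Pi'\to\Pi$ has a holomorphic section over it. Let $P_\epsilon\subset P$, $R_\epsilon\subset R$ and $\Omega\subset A$ be its preimages. By homogeneity, $\Omega$ is star-shaped and hence contractible.

The section identifies $\Omega$ with an analytic open subset of a connected component $A'$ of $A\times_\Pi\Pi'$. The variety $A'$ is affine and \'etale over $A$, so its tangent bundle is trivial. Only one point of $\Pi'$ lies over $o$, so $\Omega$ contains the whole divisor $A'_0$. Writing $\Omega^*=\Omega\setminus A'_0$, we obtain by excision
\begin{equation}\label{excision}
H_*(\Omega,\Omega^*;\ZZ)\cong H_*(A',A'^*;\ZZ).
\end{equation}

Composing $\psi$ with \eqref{torsor map} gives a morphism $g:A'^*\to\cT$. We claim that
\begin{equation}\label{equivalence}
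(g,t):\Omega^*\longrightarrow R_\epsilon\times\Gm\longrightarrow\cT\times\Gm
\end{equation}
is an isomorphism on homology with coefficients in $\Lambda$. The first arrow is a bundle of affine spaces by Step 1.

For the second arrow, let the real numbers $0<\lambda\leq1$ act on $P$ through the cocharacter $e_1$. The sets $\lambda\cdot P_\epsilon$ form a fundamental system of neighbourhoods of $C$, and the inclusions between them are homotopy equivalences. Hence $C\to P_\epsilon$ is a homology isomorphism. By (1), the map $\Gamma:P_\epsilon\to V$ is then an isomorphism on $\Lambda$-homology. The torsor $R_\epsilon\to P_\epsilon$ is the pullback of $\cT\to V$, so the claim follows by comparing Gysin sequences $r$ times.

\smallskip
\textbf{Step 3: attaching the divisor.} By Jouanolou's lemma \cite{Jou}, there is a torsor $W_1\to\cT$ under a vector bundle with $W_1$ affine. Let $W\to W_1$ be a vector bundle whose sum with the tangent bundle of $W_1$ is trivial. Then $W$ is a smooth affine variety with trivial tangent bundle, and $W\to\cT$ is a homotopy equivalence. As $A'^*$ is affine, $g$ lifts to a morphism $\tilde g:A'^*\to W$.

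Choose a closed immersion $\iota:A'\to\AA^k$ and consider
\[
i=(\tilde g,t,\iota):A'^*\longrightarrow Z=W\times\Gm\times\AA^k.
\]
This is a closed immersion, since $(t,\iota)$ is one. Its normal bundle is stably trivial, and becomes trivial after we increase $k$. Proposition \ref{attach} now gives a smooth affine variety $X\supset Z$ and a map of pairs
\[
(\Omega,\Omega^*)\longrightarrow(X,Z).
\]
By that proposition and \eqref{excision}, the map is an isomorphism on relative homology. By Step 2, $\Omega^*\to Z$ is an isomorphism on $\Lambda$-homology. The five lemma gives $H_*(X,\Lambda)\cong H_*(\Omega,\Lambda)$, so $X$ is $\Lambda$-acyclic.

Since $\cT$ is simply connected, \eqref{equivalence} shows that $\pi_1(\Omega^*)\to\pi_1(Z)\cong\ZZ$ is surjective. The map $\pi_1(Z)\to\pi_1(X)$ is surjective because $X$ is smooth. Their composite factors through $\pi_1(\Omega)=1$, so $X$ is simply connected.

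Finally, all the bundles in the tower $Z\to W\to W_1\to\cT\to V$ are Zariski locally trivial with rational fibres. Hence $X$ is birational to $V\times\AA^N$.
\end{proof}

\begin{lemma}\label{extension}
Let $\gamma:C\to V$ be a morphism to a smooth variety, and let $L_i$ be line bundles on $V$ with $\gamma^*L_i\cong M_i|_C$. If $m$ is sufficiently large in terms of $\gamma$, there are an affine \'etale morphism $\Pi'\to\Pi$ with a single point over $o$ and an extension $\Gamma:P\times_\Pi\Pi'\to V$ of $\gamma$ such that $\Gamma^*L_i$ is isomorphic to the pullback of $M_i$ for every $i$.
\end{lemma}
\begin{proof}
The line bundle $\cO_P(-C)$ has degree at least $m-2$ on each $C_j$. For large $m$, all the bundles
\[
E_k=\gamma^*T_V\otimes\cO_P(-kC)|_C,\qquad k\geq1,
\]
are therefore globally generated on each component. The exact sequences
\[
0\to E_k|_{C_j}(-1)\to E_k|_{C_1\cup\dots\cup C_j}\to E_k|_{C_1\cup\dots\cup C_{j-1}}\to0\qquad(2\leq j\leq r)
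\]
show inductively that $H^1(C,E_k)=0$. This group contains the obstruction to extending a morphism from $kC$ to $(k+1)C$. Hence $\gamma$ extends to the formal completion of $P$ along $C$.

Since $\pi$ is proper, the formal morphism comes from a morphism $P\times_\Pi\Spec\widehat\cO_{\Pi,o}\to V$ \cite[Th\'eor\`eme 5.4.1]{EGA}. The functor $S\mapsto\operatorname{Hom}(P\times_\Pi S,V)$ on $\Pi$-schemes is locally of finite presentation. Artin approximation \cite[Theorem 1.12]{Art} thus gives an \'etale neighbourhood $(\Pi',o')$ of $o$ and a morphism $\Gamma$ that agrees with the formal one on the fibre over $o'$. In particular, $\Gamma$ extends $\gamma$.

The line bundle $\Gamma^*L_i\otimes M_i^{-1}$ has degree $0$ on every $C_j$. As $(\Pi',o')$ is a rational singularity, it is trivial over a Zariski neighbourhood of $o'$ \cite[Theorem 12.1]{Lip}. It remains to shrink $\Pi'$.
\end{proof}

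\section{Contractible models of rationally connected threefolds}\label{threefolds}

Let $Y$ be a smooth projective rationally connected threefold. Then $Y$ is simply connected and $H^i(Y,\cO_Y)=0$ for $i>0$. It follows that $\Pic(Y)=H^2(Y,\ZZ)$ and $\Br(Y)=H^3(Y,\ZZ)_{\mathrm{tors}}$.

Recall that a morphism $f:\PP^1\to Y$ is \emph{very free} if $f^*T_Y$ is ample. We need two results on curves. Voisin \cite{V06} proved the integral Hodge conjecture for uniruled threefolds. Tian and Zong \cite{TZ} proved that $\CH_1$ of a smooth projective rationally connected variety is generated by rational curves. Together they show that $H_2(Y,\ZZ)$ is generated by classes of rational curves.

\begin{lemma}\label{basis}
Suppose that $r=b_2(Y)\geq2$, and let $Z\subset Y$ be a closed subset of dimension at most $1$. Then there is an injective morphism $C\to Y\setminus Z$ from a chain of $r$ rational curves whose components form a basis of $H_2(Y,\ZZ)/\mathrm{tors}$.
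\end{lemma}
\begin{proof}
Let $\Sigma\subset H_2(Y,\ZZ)/\mathrm{tors}\cong\ZZ^r$ be the set of classes of very free curves. Two very free curves can be moved to meet and then smoothed to a very free curve, so $\Sigma$ is closed under addition. Any rational curve can be smoothed to a very free curve after attaching sufficiently many very free curves \cite[II.7.9--7.10 and IV.3.9]{Kol}. Hence $\Sigma$ generates $\ZZ^r$ as a group.

Choose generators $s_1,\dots,s_k\in\Sigma$ of this group. Call a class \emph{positive} if it is a combination of the $s_j$ in which every coefficient is a positive integer. Positive classes lie in $\Sigma$. If $\sigma$ is positive and $x\in\ZZ^r$, then $x+n\sigma$ is positive for all large $n$.

Take a positive class $\sigma$ and a basis $x_1,\dots,x_r$ of $\ZZ^r$ with $\sigma\in\ZZ x_r$. Since $r\geq2$, the classes
\[
\beta_1=x_1+n\sigma,\qquad\beta_i=x_i+n'\beta_1\quad(2\leq i\leq r)
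\]
again form a basis. They lie in $\Sigma$ if we choose first $n$ and then $n'$ large.

A general deformation of a very free curve in a threefold is an embedding \cite[II.3.14]{Kol}. The embedded very free curves of class $\beta_i$ therefore cover a dense open set $U_i\subset Y$. A general deformation of such a curve that fixes one point meets any given dense open set. Away from the fixed point, it also avoids any given closed set of codimension $2$ \cite[II.3.7]{Kol}.

We may thus choose curves $C_i$ of class $\beta_i$ inductively. The curve $C_1$ avoids $Z$ and meets $U_2$. For $i\geq2$, the curve $C_i$ passes through a point of $C_{i-1}\cap U_i$ that lies on no earlier component, is otherwise disjoint from $Z\cup C_1\cup\dots\cup C_{i-1}$, and meets $U_{i+1}$ if $i<r$.
\end{proof}

\begin{theorem}\label{main}
Let $Y$ be a smooth projective rationally connected threefold with $b_3(Y)=0$. The following are equivalent:
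\begin{enumerate}
\item $\Br(Y)\otimes\Lambda=0$.
\item $Y$ is stably birational to a $\Lambda$-acyclic smooth variety.
\item For some $N$, the variety $Y\times\PP^N$ is birational to a simply connected $\Lambda$-acyclic smooth affine variety.
\end{enumerate}
In particular, $Y$ has a contractible model if and only if $\Br(Y)=0$.
\end{theorem}
\begin{proof}
Clearly (3) implies (2), and (2) implies (1) by Proposition \ref{brauer}.

Assume (1). Then $H_3(Y,\Lambda)\cong H^3(Y,\Lambda)=0$, and $H_2(Y,\Lambda)$ is torsion-free. After blowing up a point, we may suppose that $b_2(Y)\geq2$.

We apply Lemma \ref{basis} twice. Let $C'\subset Y$ be the image of a first chain, and put $V=Y\setminus C'$. Let $\gamma:C\to V$ be a second chain. We check the hypotheses of Theorem \ref{criterion} for $\gamma$.

Since $C'$ has codimension $2$, the variety $V$ is simply connected, and $H^i(Y,\Lambda)\cong H^i(V,\Lambda)$ for $i\leq2$. The map $H_j(C',\Lambda)\to H_j(Y,\Lambda)$ is an isomorphism for $j\leq3$. By duality,
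\[
H^i(V,\Lambda)\cong H_{6-i}(Y,C';\Lambda)=0\qquad\text{for }i\geq3.
\]
The components of $C$ form a basis of $H_2(Y,\ZZ)/\mathrm{tors}$, so
\[
\Pic(Y)=H^2(Y,\ZZ)\longrightarrow H^2(C,\ZZ)=\Pic(C)
\]
is an isomorphism. Hence $\Pic(V)\to\Pic(C)$ is surjective, and $\gamma$ is an isomorphism on cohomology, and so on homology, with coefficients in $\Lambda$. Theorem \ref{criterion} gives (3).
\end{proof}

\section{Application to conic bundles}\label{conics}

We recall some facts from \cite{AM,Bea}; see also \cite{Pro}. Let $S$ be a smooth projective rational surface and let $\Delta\subset S$ be a smooth irreducible curve of genus $g$. Every connected \'etale double cover of $\Delta$ is the residue of a unique conic over $\CC(S)$ that is unramified elsewhere. This conic is the generic fibre of a standard conic bundle $Y\to S$ with discriminant $\Delta$. The threefold $Y$ is rationally connected, $\Br(Y)=0$, and $b_3(Y)=2g-2$. Theorem \ref{main} therefore gives the following.

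\begin{corollary}\label{conic}
A standard conic bundle over a rational surface has a contractible model if its discriminant is a smooth irreducible curve of genus $1$.
\end{corollary}

\begin{example}\label{conic example}
Take an irreducible nodal plane curve of degree $d\geq6$ and geometric genus $1$. Let $S$ be the blow-up of $\PP^2$ at the nodes, and let $\Delta$ be the strict transform. Then $2K_S+\Delta$ is the pullback of $\cO(d-6)$. Shokurov \cite[Theorem 10.2]{Sho} proved that a standard conic bundle with $|2K_S+\Delta|\neq\emptyset$ is irrational. So the resulting threefolds are irrational, and all of them have contractible models.
\end{example}

\subsection{A nodal quartic double solid}
Over any base, let $p:\FF\to\PP^2$ be the $\PP^1$-bundle whose tautological line bundle $L$ satisfies $p_*L=\cO(1)\oplus\cO(2)$. Then $\omega_\FF\otimes L^2$ is trivial, and $H^0(L)$ has rank $9$. The module $H^0(L^2)$ has rank $31$ and consists of the expressions
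\[
q=a\xi^2+b\xi\eta+c\eta^2,
\]
where $\xi,\eta$ are fibre coordinates and $a,b,c$ are ternary forms of degrees $2,3,4$. Let $Y_q\to\FF$ be the double cover $w^2=q$. It is a conic bundle over $\PP^2$ with discriminant $b^2-4ac$, and it is birational to a quartic double solid.

We use the following known criterion.

\begin{theorem}[Koll\'ar, Totaro, Colliot-Th\'el\`ene--Pirutka]\label{degeneration}
Let $\cO$ be a discrete valuation ring with fraction field $K$ of characteristic $0$ and residue field $k=\overline{\mathbf F}_2$. Let $q\in H^0(\FF_\cO,L^2)$. Suppose that the zero scheme of $dq$ on $\FF_k$ is finite and has length $2$ at each of its points. Then a smooth projective model of $Y_{q,\bar K}$ is not universally $\CH_0$-trivial, and hence is not stably rational.
\end{theorem}

Indeed, the hypothesis says that the critical points of $q$ are almost nondegenerate. Blowing up the singular points of $Y_{q,k}$ then gives a resolution $\widetilde Y$ whose exceptional divisors are quadric cones, and the pullback of $\omega_\FF\otimes L^2$ embeds in $\Omega^2_{\widetilde Y}$; see \cite[V.5]{Kol} and \cite[Section 2]{Tot}. Thus $H^0(\widetilde Y,\Omega^2)\neq0$, so $\widetilde Y$ is not universally $\CH_0$-trivial \cite[Lemma 2.2]{Tot}. The resolution is a universally $\CH_0$-trivial morphism, and the specialization theorem \cite[Th\'eor\`eme 1.14]{CTP} applies.

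We describe the critical points over $k$ when $E=\{b=0\}$ is a smooth cubic. Let $F$ be the Frobenius of $E$ and put $\theta=F_*\cO_E/\cO_E$. Then $\theta^2\cong\omega_E\cong\cO_E$, and $\theta$ is trivial exactly when $E$ is supersingular. For a line bundle $M$ on $E$ there is an exact sequence
\begin{equation}\label{frobenius}
0\to M\to F_*(M^2)\to M\otimes\theta\to0,
\end{equation}
and the image $\sigma$ of a section $f$ of $M^2$ satisfies $df=\sigma^2$. On $E$ we may thus write
\[
da=\alpha^2,\qquad dc=\beta^2,\qquad d(ac)=a\beta^2+c\alpha^2=g^2,
\]
where $\alpha,\beta,g$ are sections of $\theta(1),\theta(2),\theta(3)$.

Assume that $\alpha$ and $\beta$ have no common zero. The derivative of $q$ along the fibres of $p$ is $b$. On $p^{-1}(E)$, the derivative along $E$ is $(\alpha\xi+\beta\eta)^2$. So the critical points lie on the section $\widetilde E$ given by $(\xi:\eta)=(\beta:\alpha)$. Identifying $\widetilde E$ with $E$, we have
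\[
L|_{\widetilde E}=\theta(3),\qquad q|_{\widetilde E}=g^2.
\]
The remaining derivative, normal to $p^{-1}(E)$, restricts on $\widetilde E$ to a section $\nu$ of $\cO_E(3)$. The critical points are the zeros of $\nu$. At a simple zero of $\nu$, the zero scheme of $dq$ has length $2$.

\begin{lemma}\label{char two}
There is a section $q$ over $k$ with the following properties:
\begin{enumerate}
\item $E$ is smooth, $\alpha$ and $\beta$ have no common zero, and $g\neq0$.
\item $\nu$ has nine simple zeros $p_1,\dots,p_9\in\widetilde E$, and $q(p_i)=0$ for all $i$.
\item The sections of $L$ that vanish at all the $p_i$ form a space of dimension $1$.
\item The forms $a,b,c$ have no common zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $E$ supersingular and trivialize $\theta$. Choose a linear form $\alpha$ and a quadratic form $\beta$ such that $\alpha\beta$ has nine distinct zeros on $E$ and $\{\alpha=\beta=0\}$ consists of two points $x_1,x_2\notin E$. By \eqref{frobenius}, there are forms $a,c$ with $da=\alpha^2$ and $dc=\beta^2$ on $E$.

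Adding $b(\lambda\xi\eta+l\eta^2)$ to $q$, with $\lambda\in k$ and $l$ linear, adds $\lambda\alpha\beta+l\alpha^2$ to $\nu$. For general $\lambda$ and $l$, all zeros of $\nu$ are then simple. This holds where $\alpha\neq0$ because linear forms generate $1$-jets on $E$, and where $\alpha=0$ because $\alpha\beta$ has simple zeros.

The image $U$ of $H^0(\FF,L)\to H^0(E,\cO(3))$ consists of the cubics in the ideal $(\alpha,\beta)$, taken modulo $b$. Thus $U$ is the hyperplane of classes of cubics $f$ with $(f/b)(x_1)=(f/b)(x_2)$, and the kernel of the restriction is spanned by $\alpha\xi+\beta\eta$. Adding to $q$ the square of a section of $L$ leaves $dq$ unchanged and alters $g$ by an arbitrary element of $U$.

We have $g\notin U$. Otherwise we could arrange that $g=0$. Then $a\beta^2=c\alpha^2$ on $E$, so $a|_E$ would be a constant multiple of $\alpha^2$, contradicting $da\neq0$.

We also have $\nu\notin U$. To see this, lift $g$ to a cubic form and write
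\[
a\beta^2+b\alpha\beta+c\alpha^2=g^2+b\nu'
\]
with $\nu'$ a cubic. Differentiating shows that $\nu'|_E=\nu$. The left side vanishes at $x_1$ and $x_2$, so $\nu'/b=(g/b)^2$ at both points. These two values are distinct because $g\notin U$.

After adding a square to $q$, we may therefore assume that $g$ is a nonzero multiple of $\nu$. This gives (1) and (2), and (3) follows from $\nu\notin U$. A common zero of $a$ and $c$ on $E$ is one of the nine zeros of $g$. Adding a general multiple of $(\alpha\xi+\beta\eta)^2$ to $q$ does not change $g$, and it removes these common zeros. This gives (4).
\end{proof}

\begin{lemma}\label{lift}
The section of Lemma \ref{char two} lifts to a finite extension $\cO$ of the ring $W(k)$ of Witt vectors in such a way that the $p_i$ lift to singular points of the surface $\{q=0\}$.
\end{lemma}
\begin{proof}
Let $\cI\subset\AA^{31}\times\FF^9$ be the $W(k)$-scheme of tuples $(q,p_1,\dots,p_9)$ such that the $1$-jet of $q$ vanishes at each $p_i$. It is locally defined by $36$ equations in a regular scheme of dimension $59$. Its dimension at our point is therefore at least $23$. It suffices to prove that the special fibre $\cI_k$ has dimension at most $22$ there, since a component of $\cI$ through the point then dominates $\Spec W(k)$.

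Let $\cI_k^\circ\subset\cI_k$ be the open neighbourhood on which property (1) holds, $dq$ has finitely many zeros, the $p_i$ are distinct, and the space in (3) has dimension at most $1$. At a point of $\cI_k^\circ$, the divisor $p_1+\dots+p_9$ is cut out both by the section $\nu$ of $\cO_E(3)$ and by the section $g$ of $\theta(3)$. So $E$ is supersingular. The morphism
\[
\cI_k^\circ\times H^0(L)\longrightarrow\AA^{31}_k,\qquad(q,p_1,\dots,p_9,h)\longmapsto q+h^2,
\]
therefore has image in a hypersurface.

The section $q+h^2$ determines $dq$, hence the $p_i$ up to order, and then the values $h(p_i)$. So the fibres have dimension at most $1$. We conclude that $\dim\cI_k^\circ+9\leq30+1$.
\end{proof}

\begin{proposition}\label{double solid}
There is a smooth projective unirational threefold $Y$ with $H^3(Y,\ZZ)=0$ that is not universally $\CH_0$-trivial.
\end{proposition}
\begin{proof}
Let $q$ be as in Lemma \ref{lift}, and identify an algebraic closure of the fraction field of $\cO$ with $\CC$. By Theorem \ref{degeneration}, no smooth projective model of $Y_{q,\CC}$ is universally $\CH_0$-trivial. The conic bundle is unirational, since the quadric $\{\eta=0,\ w^2=a\}$ provides a rational multisection. It remains to find a model with $H^3=0$.

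The sextic $\delta=b^2-4ac$ is irreducible. Otherwise, after enlarging $\cO$, we could write $\delta=b_1b_2$, where both factors reduce to the equation of $E$. On the smooth $\cO$-curve $\{b_1=0\}$ we would have $ac=(b/2)^2$. By normality, $b/2$ would be a regular section of $\cO(3)$ on that curve. Then $ac$ would be a square on $E$, contradicting $g\neq0$.

By property (4), the surface $\{q=0\}$ is a finite double cover of $\PP^2$ branched along $\{\delta=0\}$. The nine singular points have distinct images in $\PP^2$, as they do over $k$. Hence $\{\delta=0\}$ has at least nine singular points, and its geometric genus is at most $1$.

Let $S\to\PP^2$ be an embedded resolution of this curve, with strict transform $\Delta$. Near any point of $\{\delta=0\}$, the Brauer class of the generic conic is a symbol $(f,\delta)$ in which $f$ is a unit, namely $a$ or $c$. The class is therefore unramified along the exceptional curves, and its residue along $\Delta$ is an \'etale double cover.

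This cover is nontrivial, since otherwise the class would vanish and $Y_{q,\CC}$ would be rational. So $\Delta$ has genus $1$. The associated standard conic bundle $Y\to S$ is birational to $Y_{q,\CC}$ and has $b_3(Y)=0$ and $\Br(Y)=0$.
\end{proof}

\begin{corollary}\label{irrational model}
The threefold of Proposition \ref{double solid} has a contractible model. This model is a topologically contractible smooth affine variety that is unirational but not stably rational.
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} with $\Lambda=\ZZ$.
\end{proof}

When $b_3(Y)\neq0$, a chain of curves cannot carry the homology that remains after removing curves from $Y$, and our method does not apply. The obstructions of Section \ref{obstructions} suggest the next case of Question \ref{which}.

\begin{question}
Let $Y$ be a smooth projective rationally connected threefold with $\Br(Y)=0$ and a universal codimension $2$ cycle. Suppose that $J(Y)$ is isomorphic, as an unpolarized abelian variety, to a product of Jacobians of curves. Does $Y$ have a contractible model?
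\end{question}

\end{document}
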